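\documentclass{amsart}

\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.1in,top=1.3in,right=1in,bottom=1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pa}{\mathbb{P}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{On chaos and relaxation for random non-gradient ODEs on a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the solution, started at a random point, of a random Gaussian ODE on a sphere of large dimension $N$. When the external field is weak, we prove that an arbitrarily small asymmetry gives this solution a positive Lyapunov exponent in the limit $N\to\infty$, even though there may be exponentially many stable equilibria. We also show that the topology trivialization threshold is a sharp threshold for the dynamics. On one side of it the solution converges exponentially fast to a stable equilibrium. On the other it stays away from every equilibrium for a time at least of order $\sqrt N$.
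\end{abstract}

\maketitle

\section{Introduction and main results}

Random Gaussian ordinary differential equations (ODEs) on high dimensional spheres,
\[
\frac{dx}{dt}=F(x),
\]
were proposed by Crisanti and Sompolinsky~\cite{CS} and by Cugliandolo, Kurchan, Le Doussal and Peliti~\cite{CKLP} as models of disordered systems whose forces do not come from a potential. Most of the rigorous theory concerns the zeros of $F$. Fyodorov~\cite{Fyo} found a threshold at which their mean number passes from two to exponentially many. Garcia~\cite{Gar} counted those with a given number of unstable directions, and Kivimae~\cite{Kiv} proved that the total number and the number of stable equilibria concentrate for homogeneous fields of high degree. See \cite{BFK} for a related model on $\R^N$. These counts are made in order to learn what the solutions do. Does a typical solution settle at one of the stable equilibria, or is it chaotic? Does its behavior change at the threshold where the number of equilibria explodes, as was suggested for neural networks in \cite{WT}? This paper is about these two questions.

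We use the model of \cite{Fyo,Gar} with polynomial covariances, rescaled to the unit sphere $S^{N-1}\subset\R^N$. Thus
\[
F(x)=f(x)-\ip{x}{f(x)}x,
\]
where $f$ is a centered Gaussian field on $\R^N$ with
\begin{equation}\label{eq:cov}
\E[f_i(x)f_j(y)]=\frac1N\Big(\delta_{ij}\,\Phi(\ip xy)+x_jy_i\,\Phi_2(\ip xy)\Big),\qquad \Phi=\sigma^2+\Phi_1 .
\end{equation}
Here $\sigma\ge0$ is the strength of a constant external field, which we have included in $f$, and
\[
\Phi_1(q)=\sum_{k=1}^d a_kq^k,\qquad \Phi_2(q)=\sum_{k=1}^d \tau_k\,ka_kq^{k-1},\qquad a_k\ge0,\quad -\frac1k\le\tau_k\le1 .
\]
The part of $f$ of degree $k$ is a gradient when $\tau_k=1$, and has independent coordinates when $\tau_k=0$. We choose the unit of time so that $\Phi_1'(1)=1$. The numbers $p_k=ka_k$ then sum to one, and we set
\[
b=\sqrt{\Phi(1)},\qquad \tau=\sum_kp_k\tau_k,\qquad \nu=\Big(\sum_kp_k\tau_k^2\Big)^{1/2}.
\]
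The parameters $b$ and $\tau$ are those of \cite{Fyo,Gar}. We assume throughout that $\nu<1$. This holds for every non-gradient field whose linear part is not purely antisymmetric. The main example is the family $\Phi_2=\tau\Phi_1'$, $0\le\tau<1$, of \cite{CKLP}, in which $1-\tau$ measures the asymmetry of the interactions.

The mean number of equilibria tends to two if $b>1$ and has exponential rate $\log(1/b)$ if $b<1$, see \cite{Fyo}. In the second case, provided $b^2+\tau>0$, the mean number of stable equilibria has the rate
\begin{equation}\label{eq:garcia}
\log\frac1b-\frac{(1-b^2)(1+\tau)}{2(b^2+\tau)},
\end{equation}
see \cite{Gar}. This is positive when $\tau$ is close to one.

Let $\psi_t$ be the flow of $F$ on $S^{N-1}$. Let $x_0$ be uniform on $S^{N-1}$ and let $\xi$ have law $\mathcal N(0,I/N)$, with $f,x_0,\xi$ independent. We write $x_t=\psi_t(x_0)$ and $\xi^\perp=\xi-\ip{\xi}{x_0}x_0$. The letters $c$ and $M$ denote positive constants that depend only on the model and may change from line to line.

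Our first result is that the solution is chaotic however weak the asymmetry is.

\begin{theorem}\label{thm:chaos}
Suppose that $\Phi_1$ is not linear, that $\tau_k\ge0$ for all $k$, and that $\Phi_2\le\rho\,\Phi_1'$ on $[0,1]$ for some $\rho\in(0,1)$. There are $\sigma_0,\gamma,c,M>0$, depending only on $\Phi_1$ and $\Phi_2$, such that the following holds for $0\le\sigma\le\sigma_0$.
\begin{enumerate}
\item With probability at least $1-Me^{-c\sqrt N}$,
\[
|D\psi_t(x_0)\,\xi^\perp|\ge c\,e^{\gamma t}\qquad\text{for all }0\le t\le c\log N .
\]
\item Let $N^{-c}\le r\le1/4$ and $x_0'=(x_0+r\xi)/|x_0+r\xi|$. With probability at least $1-Me^{-c\sqrt N}$ there is a time $t\le M\log(1/r)$ at which $|\psi_t(x_0)-\psi_t(x_0')|\ge c$.
\end{enumerate}
\end{theorem}

In particular the maximal Lyapunov exponent, defined as in the physics literature by letting $N\to\infty$ before $t\to\infty$, is at least $\gamma$. The theorem covers the family $\Phi_2=\tau\Phi_1'$ for every nonlinear $\Phi_1$ and every $\tau\in[0,1)$. Take for instance $\sigma=0$, $\Phi_1(q)=q^k/k$ with $k\ge9$, and $\tau<1$ such that \eqref{eq:garcia} is positive. By \cite{Kiv} a typical field has exponentially many stable equilibria, and by Theorem~\ref{thm:chaos} its typical solution is nevertheless chaotic.

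For $\tau=0$, chaos is predicted by the method of Sompolinsky, Crisanti and Sommers~\cite{SCS}, which reduces the stationary mean-field equations to a one-dimensional Schr\"odinger problem. For $\tau>0$ the equations contain a memory term and this reduction is lost. Fournier and Urbani~\cite{FU} recently integrated them numerically, with a soft confinement in place of the sphere, and concluded that the exponent is positive for every $\tau\in[0,1)$. Theorem~\ref{thm:chaos} proves this prediction for the spherical model. We do not assume that the dynamics becomes stationary.

Our next two results hold for all $\sigma$ and all signs of the $\tau_k$, and they reach far beyond the time $\log N$ at which chaos has amplified the finite size fluctuations. Together they show that the dynamics changes exactly at $b=1$.

\begin{theorem}\label{thm:motion}
If $b<1$, then with probability at least $1-Me^{-cN}$,
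\[
|F(x_t)|\ge c\qquad\text{and}\qquad \dist\big(x_t,\{x\in S^{N-1}:F(x)=0\}\big)\ge c\qquad\text{for all }0\le t\le c\sqrt N .
\]
\end{theorem}

\begin{theorem}\label{thm:relax}
If $b>1$, then with probability at least $1-MN^{-1/2}$ there is an equilibrium $x_\infty$ with no unstable directions such that
\[
|x_t-x_\infty|\le Me^{-ct}\qquad\text{for all }t\ge0 .
\]
\end{theorem}

Thus the sign of \eqref{eq:garcia} has no effect on whether the solution comes to rest on these time scales. By Markov's inequality, for a typical field with $b<1$ only an exponentially small fraction of the sphere comes near any equilibrium before time $c\sqrt N$. Some asymmetry is necessary for this. For a gradient field, $\int_0^\infty|F(x_t)|^2dt$ is at most the oscillation of the potential, which is of order one.

The failure of stable equilibria to attract the mean-field dynamics was observed numerically in \cite{CKLP} and by Fournier, Pacco, Ros and Urbani~\cite{FPRU}. The question of how the time needed to fall into a trap grows with $N$ is raised in \cite{CKLP}. For stable equilibria at zero temperature, Theorem~\ref{thm:motion} gives a polynomial lower bound. The closest rigorous results that we know concern gradient systems. For these the mean-field equations on bounded time intervals were derived in \cite{BDG}. Huang and Sellke proved that low temperature Langevin dynamics mixes rapidly in the topologically trivial phase \cite{HS1}, and that without an external field Langevin dynamics does not find strictly stable local optima in bounded time \cite{HS2}. Auffinger and Biswas~\cite{AB} treat two gradient systems with a non-reciprocal coupling, and describe the large time behavior at high temperature and in the quadratic case.

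We leave several questions open. We expect chaos for every $b<1$, but prove it only for weak fields and $\tau_k\ge0$. We also expect the time $\sqrt N$ to be far from optimal, and we do not treat the critical case $b=1$.

All three theorems are proved by comparing $F$ with a single deterministic vector field $F_\infty$, which lives on the unit sphere of a Hilbert space spanned by rooted trees. Trees are known to describe the iterates of first order algorithms on random matrices, see Jones and Pesenti~\cite{JP}. Here they give an autonomous ODE, which can be studied by Hilbert space geometry. When $b<1$ the field $F_\infty$ has no zeros, and not even approximate ones, although the mean number of zeros of $F$ is exponentially large.

The plan of the paper is the following. Section~\ref{sec:field} constructs $F_\infty$, and Section~\ref{sec:zeros} studies its equilibria on the two sides of $b=1$. In Section~\ref{sec:chaos} we prove that its solutions separate exponentially. Section~\ref{sec:coupling} compares $F$ with $F_\infty$ up to times of order $\sqrt N$, using a Gaussian lemma whose proof is given in Section~\ref{sec:gauss}. The theorems above are deduced in Section~\ref{sec:main}.

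\section{A vector field on the space of rooted trees}\label{sec:field}

For a real Hilbert space $E$, let $\Sym^kE\subset E^{\otimes k}$ be the space of symmetric tensors, and put
\[
\FF(E)=\R^3\oplus\Sym^1E\oplus\dots\oplus\Sym^dE .
\]
The standard basis $o_0,o_1,o_2$ of $\R^3$ will represent the external field, the initial point and its perturbation. A linear contraction $j:E\to E'$ induces the contraction $\FF(j)=I\oplus j\oplus\dots\oplus j^{\otimes d}$. Let $\Theta$ be the operator on $\FF(E)$ that vanishes on $\R^3$ and equals $\tau_k$ on $\Sym^kE$. It commutes with the maps $\FF(j)$. Define
\[
\varphi(x)=\big(\sigma o_0,\ \sqrt{a_1}\,x,\ \dots,\ \sqrt{a_d}\,x^{\otimes d}\big)\in\FF(E).
\]
Directly from the definitions,
\begin{gather}
\ip{\varphi(x)}{\varphi(y)}=\Phi(\ip xy),\qquad D\varphi(x)^*\Theta\varphi(y)=\Phi_2(\ip xy)\,y,\label{eq:phi}\\
\FF(j)\varphi(x)=\varphi(jx),\qquad \FF(j)D\varphi(x)=D\varphi(jx)\,j.\label{eq:functor}
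\end{gather}
If $|x|=1$, then $\|D\varphi(x)\|\le\sqrt d$. If also $z\perp x$, then the component of $D\varphi(x)z$ in $\Sym^kE$ has norm $\sqrt{p_k}\,|z|$ and is orthogonal to $\varphi(x)$.

To a bounded linear map $W:\FF(E)\to E$ we attach the polynomial vector fields
\[
f_W(x)=W\varphi(x)+D\varphi(x)^*\Theta W^*x,\qquad F_W(x)=f_W(x)-\ip{x}{f_W(x)}x .
\]
The map $W\mapsto f_W$ is linear, and the $C^1$ norm of $f_W$ on $\{|x|\le2\}$ is at most $M\|W\|$, whatever the dimension of $E$. The field $F_W$ is tangent to the unit sphere and generates a global flow on it.

\begin{lemma}\label{lem:natural}
Let $j:E\to E'$ be a linear isometry, and let $W:\FF(E)\to E$ and $W':\FF(E')\to E'$ satisfy $W'^*j=\FF(j)W^*$. Then
\[
f_{W'}(jx)-jf_W(x)=\big(W'\FF(j)-jW\big)\varphi(x).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:functor}, $\FF(j^*)D\varphi(jx)=D\varphi(x)j^*$. Taking adjoints gives $D\varphi(jx)^*\FF(j)=jD\varphi(x)^*$, so the second terms of $f_{W'}(jx)$ and $jf_W(x)$ are equal.
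\end{proof}

Now set $H_0=\{0\}$ and $H_{n+1}=\FF(H_n)$. Applying $\FF$ repeatedly to the inclusion $H_0\subset H_1$ gives inclusions $H_n\subset H_{n+1}$. Let $H$ be the completion of the union. The identity maps $\FF(H_n)\to H_{n+1}$ extend to a surjective isometry
\[
V:\FF(H)\to H .
\]
The space $H$ has an orthonormal basis indexed by the finite rooted trees in which each vertex has at most $d$ children and each leaf is labelled $o_0$, $o_1$ or $o_2$. The map $V$ joins a family of trees to a new root. The \emph{limiting field} is $F_\infty=F_V$.

\section{On the equilibria of the limiting field}\label{sec:zeros}

\begin{theorem}\label{thm:nozero}
If $b<1$, then $\inf\{|F_\infty(x)|:x\in H,\ |x|=1\}>0$.
\end{theorem}

The proof splits $V$ into two orthogonal pieces in a continuously varying proportion. This is a Hilbert space version of the correlated copies of the disorder used in overlap gap arguments \cite{HS0,HS2}. Each proportion in a certain range determines the Lagrange multiplier of an approximate zero, and two proportions give different answers.

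\begin{proof}
Fix $r_1<r_2$ in the interval $(\max(b,\nu),1)$ with $|r_1+\tau/r_1|\ne|r_2+\tau/r_2|$, and fix $\delta\in(0,1)$ with $\Phi'(1-\delta)>r_2^2$. Let $x\in H$ be a unit vector, $\epsilon=|F_\infty(x)|$ and $\lambda=\ip{x}{f_V(x)}$. It suffices to prove
\begin{equation}\label{eq:twovalues}
|\lambda|=|r+\tau/r|+O(\epsilon)\qquad\text{for }r=r_1\text{ and }r=r_2,
\end{equation}
with an implied constant that does not depend on $x$.

Repeat the construction of $H$ with $\hat H_{n+1}=\FF(\hat H_n)\oplus\FF(\hat H_n)$. This gives a Hilbert space $\hat H$ and two isometries $V',V'':\FF(\hat H)\to\hat H$ with orthogonal ranges. For $\theta\in[0,\pi/2]$, the map $V_\theta=\cos\theta\,V'+\sin\theta\,V''$ is an isometry. The relation
\[
j_\theta V=V_\theta\FF(j_\theta)
\]
defines an isometry $j_\theta$ on each $H_n$ by induction, and hence an isometry $j_\theta:H\to\hat H$ that is strongly continuous in $\theta$. Since $V$ is onto, $V_\theta^*j_\theta=\FF(j_\theta)V^*$. With $y=j_\theta x$, Lemma~\ref{lem:natural} gives
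\begin{equation}\label{eq:approxzero}
|f_{V_\theta}(y)-\lambda y|=\epsilon .
\end{equation}
Let $P=j_0j_0^*$ be the projection onto the range of $j_0$. Then $P=V'\FF(P)V'^*$, and so
\begin{equation}\label{eq:PV}
PV_\theta=\cos\theta\,V'\FF(P).
\end{equation}

We now choose $\theta$. Put $w=(I-P)y$ and $u=(I-P)V_\theta\varphi(y)$. By \eqref{eq:PV} and the convexity of $\Phi$ on $[0,1]$,
\[
|u|^2=\Phi(1)-\cos^2\theta\;\Phi(1-|w|^2)\ge\Phi'(1-|w|^2)\,|w|^2 .
\]
The continuous function $|w|^2$ equals $0$ at $\theta=0$ and $1$ at $\theta=\pi/2$. Let $\theta_*$ be the largest angle at which it equals $\delta$. The ratio $|u|/|w|$ exceeds $r_2$ at $\theta_*$ and equals $b<r_1$ at $\pi/2$. Given $r\in\{r_1,r_2\}$, we can therefore fix $\theta$ so that
\[
|w|^2\ge\delta,\qquad |u|=r|w| .
\]

For $z\in\ker P$ let $Sz=V_\theta\Theta D\varphi(y)z$. By \eqref{eq:PV} and \eqref{eq:functor}, $Sz\in\ker P$. Hence $\ip{Sz}{y}=\ip{Sz}{w}$, and pairing \eqref{eq:approxzero} with $z$ gives
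\begin{equation}\label{eq:tested}
\big|\ip uz+\ip{Sz}{w}-\lambda\ip wz\big|\le\epsilon|z| .
\end{equation}
For the same reason, and by \eqref{eq:phi},
\begin{equation}\label{eq:Su}
\ip{Sz}{u}=\ip{Sz}{V_\theta\varphi(y)}=\tau\ip zw .
\end{equation}

Write $u=\mu w+z$ with $z\perp w$. Then $z\in\ker P$ and $z\perp y$, so $|Sz|=\nu|z|$. By \eqref{eq:Su}, $Sz\perp u$. The distance from $w$ to the line $\R u$ is $|w||z|/|u|=|z|/r$. It follows that $|\ip{Sz}{w}|\le(\nu/r)|z|^2$, and \eqref{eq:tested} yields
\[
(1-\nu/r)\,|z|\le\epsilon .
\]
Thus $|z|=O(\epsilon)$ and $|\mu|=r+O(\epsilon)$. Next apply \eqref{eq:tested} to the vector $\mu w$. By \eqref{eq:Su} we have $\mu\ip{Sw}{w}=\ip{Sw}{u-z}=\tau|w|^2+O(\epsilon)$, and therefore
\[
(\mu^2+\tau-\lambda\mu)\,|w|^2=O(\epsilon).
\]
Since $|w|^2\ge\delta$ and $|\lambda|\le b+\sqrt d$, this proves \eqref{eq:twovalues}.
\end{proof}

On the other side of the threshold, $F_\infty$ has a Lyapunov function even though it is not a gradient.

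\begin{theorem}\label{thm:sink}
If $b>1$, the solution of $\dot X=F_\infty(X)$ with $X_0=Vo_1$ converges to a zero $X_*$ of $F_\infty$. The spectrum of the operator $DF_\infty(X_*)$ on $H$ lies in the open left half-plane.
\end{theorem}

\begin{proof}
For a unit vector $x$ set $\mathcal E=\ip{x}{V\varphi(x)}$ and $v=V\varphi(x)-\mathcal Ex$, so that $|v|^2=b^2-\mathcal E^2$. All sums below run over the $k$ with $p_k>0$. Splitting by degree, we can write $VD\varphi(x)=\sum\sqrt{p_k}S_k$ on $x^\perp$, where the $S_k:x^\perp\to H$ are isometries whose ranges are orthogonal to each other and to $V\varphi(x)$. Put $e_k=v+p_k^{-1/2}S_k^*x$. The spherical gradient of $\mathcal E$ and the limiting field are
\[
\nabla\mathcal E=\sum p_ke_k,\qquad F_\infty(x)=v+\sum p_k\tau_k(e_k-v)=(1-\tau)v+\sum p_k\tau_ke_k .
\]
Bessel's inequality gives
\[
\sum p_k|e_k-v|^2=\sum|S_k^*x|^2\le1-\mathcal E^2/b^2=|v|^2/b^2 .
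\]
This implies both $|F_\infty(x)|\le2|v|$ and
\[
2\ip{\nabla\mathcal E}{v}\ge\sum p_k|e_k|^2+(1-b^{-2})|v|^2 .
\]
In $L^2(p)$ the sequences $(1)_k$ and $(\tau_k)_k$ have norms $1$ and $\nu$ and inner product $\tau$. The sum of their two outer products is therefore bounded below by $\tau-\nu$, which means that $2\ip{\sum p_ke_k}{\sum p_k\tau_ke_k}\ge(\tau-\nu)\sum p_k|e_k|^2$. Along the flow we obtain
\[
2\dot{\mathcal E}\ge(1-\nu)\sum p_k|e_k|^2+(1-\tau)(1-b^{-2})\,(b^2-\mathcal E^2).
\]
At time zero $\mathcal E=\ip{o_1}{\varphi(X_0)}=0$. Hence $b-\mathcal E$, $|v|$ and $|F_\infty(X_t)|$ decay exponentially, and $X_t$ converges to a zero $X_*$ with $V\varphi(X_*)=bX_*$. By \eqref{eq:phi}, its Lagrange multiplier is $\lambda_*=b+\tau/b$. Note that $\lambda_*>1+\tau>0$.

We turn to the spectrum. Differentiating $\ip{x}{F_\infty(x)}=\ip{x}{f_V(x)}(1-|x|^2)$ at $X_*$ shows that $DF_\infty(X_*)$ preserves $X_*^\perp$ and acts as $-2\lambda_*$ on the quotient. On $X_*^\perp$ it equals $S+B-\lambda_*$, where
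\[
S=\sum\sqrt{p_k}\,S_k,\qquad B=\sum\sqrt{p_k}\,\tau_kS_k^* .
\]
Indeed, the only other term is given by the bilinear form $b^{-1}\ip{D^2\varphi(X_*)[z,z']}{\Theta\varphi(X_*)}$, which vanishes for $z,z'\perp X_*$. As operators on $X_*^\perp$ we have $\|S\|=1$, $\|B\|\le\nu$ and $BS=\tau$. Thus for complex $\zeta$ with $|\zeta|>1$ the operator
\[
\zeta+\tau/\zeta-S-B=\zeta\,(I-B/\zeta)(I-S/\zeta)
\]
is invertible. Every nonzero complex number has the form $\zeta+\tau/\zeta$ with $|\zeta|^2\ge|\tau|$. If $|\zeta|\le1$, its real part is at most $|\zeta|+\tau/|\zeta|\le1+\tau$. So the spectrum of $S+B$ has real part at most $1+\tau<\lambda_*$.
\end{proof}

\section{Exponential separation for the limiting flow}\label{sec:chaos}

In this section $\Phi_1$ and $\Phi_2$ satisfy the hypotheses of Theorem~\ref{thm:chaos} and $0\le\sigma\le1$. Constants depend only on $\Phi_1$ and $\Phi_2$. Let $o$ be a unit vector in the span of $o_1,o_2$ with $q_0=\ip{o}{o_1}\in[0,1)$. Let $X_t$ and $X_t'$ be the solutions of $\dot X=F_\infty(X)$ started at $Vo_1$ and $Vo$.

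\begin{theorem}\label{thm:separate}
There are $c,\gamma_0,\delta_0>0$ with the following property. If $|X_s-X_s'|\le\delta_0$ for all $s\le t$, then
\[
|X_t-X_t'|\ge c\,e^{(\gamma_0-\sigma)t}\,|X_0-X_0'| .
\]
\end{theorem}

We shall compare the linearized flow with a slightly weaker linear evolution $U$. The constraint $|X_t|=1$ prevents $U$ from decaying faster than $e^{-\sigma t}$. The main task is to show that restoring the missing part strictly increases the growth rate. This is where the asymmetry is used.

Write $C(t,s)=\ip{X_t}{X_s}$ and $\lambda_t=\ip{X_t}{f_V(X_t)}$. Put $\varrho=\rho^{1/4}$ and split $\Phi_1'=K+K_+$, where
\[
K(q)=\varrho\,\Phi_1'(q)+(1-\varrho)\frac{\Phi_1(q)}q=\sum_k\kappa_kq^{k-1},\qquad K_+(q)=(1-\varrho)\sum_k(k-1)a_kq^{k-1}.
\]
On $[0,1]$ we have $\Phi_1(q)\le qK(q)$. Since $\Phi_1$ is not linear, $K_+$ is positive and increasing on $(0,1]$. In $\mathcal K=\bigoplus_{k:\,a_k>0}H^{\otimes(k-1)}$ consider the vectors
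\[
\alpha_t=\Big(\sqrt{\kappa_k}\,X_t^{\otimes(k-1)}\Big)_k,\qquad \beta_t=\Big(\frac{p_k\tau_k}{\sqrt{\kappa_k}}\,X_t^{\otimes(k-1)}\Big)_k .
\]
They satisfy $\ip{\alpha_t}{\alpha_s}=K(C(t,s))$ and $\ip{\beta_t}{\alpha_s}=\Phi_2(C(t,s))$. Since $\kappa_k\ge\varrho p_k$ and $0\le\tau_k\le1$,
\begin{equation}\label{eq:beta}
0\le\ip{\beta_t}{\beta_s}\le\varrho^{-1}\Phi_2(C(t,s))\le\varrho^2K(C(t,s))\qquad\text{whenever }C(t,s)\ge0 .
\end{equation}

On the full Fock space $\bigoplus_{n\ge0}\mathcal K^{\otimes n}$, with vacuum vector $\Omega$, let $\ell(\alpha)$ be tensor multiplication by $\alpha$ on the left. Then $\ell(\beta)^*\ell(\alpha)=\ip\beta\alpha I$. For $t\ge s\ge0$ define
\[
\partial_tU(t,s)=\big(\ell(\alpha_t)+\ell(\beta_t)^*-\lambda_t\big)U(t,s),\qquad U(s,s)=I,
\]
and
\[
R(t,s)=\ip{\Omega}{U(t,s)\Omega},\qquad Z(t,s)=|U(t,s)\Omega| .
\]
We have $|\alpha_t|\le1$, $|\beta_t|\le1$ and $|\lambda_t|\le2+\sqrt d$. With $L=4+\sqrt d$ it follows that $\|U(t,s)\|\le e^{L(t-s)}$.

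Expand $U(t,s)$ as $e^{-\int_s^t\lambda}$ times the absolutely convergent series of time-ordered words in the letters $\ell(\alpha)$ and $\ell(\beta)^*$. In each word, replace adjacent pairs $\ell(\beta)^*\ell(\alpha)$ by scalars for as long as this is possible. What survives is a string of letters $\ell(\alpha)$ followed by a string of letters $\ell(\beta)^*$. The gaps before, between and after the surviving letters are filled by arbitrary words that reduce completely. The completely reducing words on an interval, with the exponential factor of that interval, sum to $R$. Therefore $U(t,s)=\sum_{n\ge0}\sum_{j=0}^nU_{n,j}$, where $U_{0,0}=R(t,s)I$ and
\begin{multline}\label{eq:normal}
U_{n,j}=\int_{t>s_1>\dots>s_n>s}R(t,s_1)R(s_1,s_2)\cdots R(s_n,s)\\
\times\ell(\alpha_{s_1})\cdots\ell(\alpha_{s_{n-j}})\,\ell(\beta_{s_{n-j+1}})^*\cdots\ell(\beta_{s_n})^*\,ds_1\cdots ds_n .
\end{multline}
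The component of $U(t,s)\Omega$ in $\mathcal K^{\otimes n}$ is $u_n(t,s)=U_{n,0}\Omega$. The case $n=1$ gives
\begin{equation}\label{eq:dyson}
\partial_tR(t,s)=-\lambda_tR(t,s)+\int_s^t\Phi_2(C(t,u))R(t,u)R(u,s)\,du .
\end{equation}
For a function $Y$ of two times, write
\[
(\mathcal RY)(t,t')=\int_0^t\!\!\int_0^{t'}R(t,s)R(t',s')Y(s,s')\,ds'ds,\qquad R_0(t,t')=R(t,0)R(t',0).
\]
Finally let $Q(t,t')=\ip{X_t}{X'_{t'}}$ and $\Delta=C-Q$.

\begin{lemma}\label{lem:dmft}
We have
\begin{equation}\label{eq:CQ}
C=R_0+\mathcal R\Phi(C),\qquad Q=q_0R_0+\mathcal R\Phi(Q).
\end{equation}
Moreover $0\le Q\le C$ and $\Delta(t,s)=\frac12\ip{X_t-X_t'}{X_s-X_s'}$. For $t\ge u\ge s$,
\begin{equation}\label{eq:harnack}
\begin{gathered}
R(t,s)\ge R(t,u)R(u,s),\qquad R(t,s)\ge e^{-L(t-s)},\\
C(t,s)\ge e^{-L(t-s)},\qquad \Delta(t,s)\ge e^{-L(t-s)}\Delta(s,s).
\end{gathered}
\end{equation}
\end{lemma}

Equations \eqref{eq:dyson} and \eqref{eq:CQ} are the zero temperature mean-field equations of \cite{CKLP,FU}. The representation of solutions of \eqref{eq:dyson} by non-crossing pairings goes back to Guionnet and Mazza~\cite{GM}.

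\begin{proof}
Let $Y_t=R(t,0)X_0+\int_0^tR(t,s)V\varphi(X_s)\,ds$. Put $B_t=D\varphi(X_t)^*\Theta V^*$ and $m(t,s)=\Phi_2(C(t,s))R(t,s)$. By \eqref{eq:phi} and \eqref{eq:dyson},
\[
B_tY_t=\int_0^tm(t,s)X_s\,ds,\qquad \dot Y_t=V\varphi(X_t)-\lambda_tY_t+\int_0^tm(t,s)Y_s\,ds .
\]
Since $\dot X_t=V\varphi(X_t)+(B_t-\lambda_t)X_t$, the difference $w=X-Y$ solves $\dot w_t=(B_t-\lambda_t)w_t+\int_0^tm(t,s)w_s\,ds$ with $w_0=0$. Hence $X=Y$. A rotation of $\R^3$ that fixes $o_0$ and takes $o_1$ to $o$ induces an orthogonal map of $H$ commuting with $F_\infty$. So $X'$ has the same $C$, $\lambda$ and $R$ as $X$, and has the analogous representation. The vectors $X_0$ and $X_0'$ are orthogonal to every $V\varphi(x)$. Taking inner products now gives \eqref{eq:CQ}.

Suppose that $C\ge0$ on $[0,t_1]^2$. Because $\tau_k\ge0$, every completely reducing word then contributes a nonnegative amount to $R(t,s)$ for $s\le t\le t_1$. Keeping only the concatenations of such words on $(u,t)$ and $(s,u)$, or only the empty word, gives the first two inequalities in \eqref{eq:harnack}. Then $C\ge R_0>0$ on $[0,t_1]^2$. By continuity, $C>0$ everywhere.

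The Volterra equation for $Q$ has at most one bounded solution. Its Picard iterates, started from zero, are symmetric, increasing and bounded by $C$. Thus $Q$ is symmetric and $0\le Q\le C$, and the formula for $\Delta$ follows. The last two inequalities in \eqref{eq:harnack} come from inserting $R(t,v)\ge e^{-L(t-s)}R(s,v)$, $v\le s$, into the equation for $C$ and into
\begin{equation}\label{eq:Delta}
\Delta=(1-q_0)R_0+\mathcal R\big(\Phi(C)-\Phi(Q)\big),
\end{equation}
in both of which all terms are nonnegative.
\end{proof}

Define $\Gamma(t,t';s,s')=\ip{U(t,s)\Omega}{U(t',s')\Omega}$. By \eqref{eq:normal}, this is the sum over $n\ge0$ of
\begin{equation}\label{eq:ladder}
\ip{u_n(t,s)}{u_n(t',s')}=\iint R(t,s_1)\cdots R(s_n,s)\;R(t',s_1')\cdots R(s_n',s')\prod_{i=1}^nK(C(s_i,s_i')),
\end{equation}
where the two integrals run over decreasing sequences in $(s,t)$ and $(s',t')$. These are the terms of a Neumann series. Namely, for a constant $a$ and a locally bounded function $J$, the equation $Y=aR_0+\mathcal R\big(J+K(C)Y\big)$ has the solution
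\begin{equation}\label{eq:green}
Y(t,t')=a\,\Gamma(t,t';0,0)+\int_0^t\!\!\int_0^{t'}\Gamma(t,t';s,s')J(s,s')\,ds'ds .
\end{equation}
Since $R$ and $K(C)$ are nonnegative, locally bounded subsolutions lie below \eqref{eq:green} and supersolutions lie above it. The same holds with any other origin of time.

\begin{lemma}\label{lem:nodecay}
For all $t\ge0$ we have $Z(t,0)\ge e^{-\sigma t}$.
\end{lemma}

\begin{proof}
Fix $s\le t$. In the expansion \eqref{eq:ladder} of $Z(t,0)^2$, keep only the configurations in which every pair $(s_i,s_i')$ lies in $(s,t)^2$ or in $(0,s)^2$. Apply the first inequality of \eqref{eq:harnack} to the two factors $R$ that cross $s$. This gives $Z(t,0)\ge Z(t,s)Z(s,0)$.

Next, $C\le R_0+\mathcal R(\sigma^2+K(C)C)$. By \eqref{eq:green} and the Cauchy--Schwarz inequality,
\[
1=C(t,t)\le Z(t,0)^2+\sigma^2\Big(\int_0^tZ(t,s)\,ds\Big)^2 .
\]
Together these bounds give $Z(t,0)^{-1}\le1+\sigma\int_0^tZ(s,0)^{-1}ds$, and Gronwall's lemma concludes the proof.
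\end{proof}

The next lemma says that the vacuum vector almost realizes the norm of $U$. It is a variant of Bo\.zejko's inequality \cite{Boz}. The square root is the improvement that Kemp and Speicher~\cite{KS} found for holomorphic polynomials in free circular variables.

\begin{lemma}\label{lem:haagerup}
There is a constant $M_0$ such that $\|U(t,s)\|\le M_0\sqrt{1+t-s}\;Z(t,s)$ for all $t\ge s\ge0$.
\end{lemma}

\begin{proof}
The operator $U_{n,j}$ vanishes on tensors of order less than $j$. On the others it acts on the first $j$ factors by a map $\mathcal K^{\otimes j}\to\mathcal K^{\otimes(n-j)}$. The squared Hilbert--Schmidt norm of this map is the integral \eqref{eq:ladder} for $|u_n(t,s)|^2$, with the last $j$ factors $K(C(s_i,s_i'))$ replaced by $\ip{\beta_{s_i}}{\beta_{s_i'}}$. By \eqref{eq:beta} and positivity, $\|U_{n,j}\|\le\varrho^j|u_n(t,s)|$. Hence
\[
\|U(t,s)\|\le\frac1{1-\varrho}\sum_{n\ge0}|u_n(t,s)| .
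\]
Let $n_0=(2L+3)(t-s)$. The terms with $n\le n_0$ sum to at most $\sqrt{1+n_0}\,Z(t,s)$. Since $|u_n(t,s)|\le e^{L(t-s)}(t-s)^n/n!$, the remaining terms sum to at most $e^{(L+3)(t-s)-n_0}=e^{-L(t-s)}$, and this is at most $R(t,s)\le Z(t,s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separate}]
Set $c_1=e^{-4L}K_+(e^{-L})/(2M_0^2)$. Choose $L_0>1$, and then $\delta_0>0$, so that
\begin{equation}\label{eq:L0}
c_1\int_1^{L_0}\frac{du}{1+u}\ge2,\qquad \Phi''(1)\,\delta_0^2\le K_+(e^{-LL_0}).
\end{equation}
We will bound $y(t)=\Delta(t,t)/Z(t,0)^2$ from below for all $t$ that satisfy the hypothesis of the theorem.

Suppose that $t\ge L_0$, and let $\mathcal I=[t-L_0,t]$. On $\mathcal I^2$ we have $0\le\Delta\le\delta_0^2/2$ and $C\ge e^{-LL_0}$. By convexity and \eqref{eq:L0},
\[
\Phi(C)-\Phi(Q)\ge\big(\Phi'(C)-\Phi''(1)\Delta\big)\Delta\ge K(C)\Delta+\tfrac12K_+(C)\Delta\qquad\text{on }\mathcal I^2 .
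\]
Discard from \eqref{eq:Delta} the first term and the part of the integral outside $\mathcal I^2$. Comparison with \eqref{eq:green}, with the origin of time at $t-L_0$, gives
\[
\Delta(t,t)\ge\frac12\iint_{\mathcal I^2}\Gamma(t,t;s,s')\,K_+(C(s,s'))\,\Delta(s,s')\,ds\,ds' .
\]
We keep only the region $t-L_0\le s'\le t-1$, $s'\le s\le s'+1$. There \eqref{eq:harnack} and \eqref{eq:ladder} give
\[
\Gamma(t,t;s,s')\ge e^{-L}Z(t,s)^2,\qquad C(s,s')\ge e^{-L},\qquad \Delta(s,s')\ge e^{-L}\Delta(s',s').
\]
By Lemma~\ref{lem:haagerup},
\[
Z(t,0)\le\|U(t,s)\|\,\|U(s,s')\|\,Z(s',0)\le M_0e^L\sqrt{1+t-s'}\;Z(t,s)Z(s',0).
\]
Combining the last three displays, we arrive at the renewal inequality
\[
y(t)\ge c_1\int_1^{L_0}\frac{y(t-u)}{1+u}\,du\ge2\min_{[t-L_0,\,t-1]}y .
\]

For $t\le L_0$, \eqref{eq:Delta} gives $y(t)\ge(1-q_0)e^{-4LL_0}$. By induction on $\lfloor t\rfloor$ it follows that
\[
y(t)\ge(1-q_0)\,e^{-4LL_0}\,2^{t/L_0-1}.
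\]
Since $|X_t-X_t'|^2=2y(t)Z(t,0)^2$ and $|X_0-X_0'|^2=2(1-q_0)$, Lemma~\ref{lem:nodecay} proves the theorem with $\gamma_0=(\log2)/(2L_0)$.
\end{proof}

For a gradient field one would have $\varrho=1$, and the proof of Lemma~\ref{lem:haagerup} would give only the power $3/2$ in place of $1/2$. The kernel in \eqref{eq:L0} would then be integrable, and the argument would fail.

\section{Solutions in finite dimension and the limiting field}\label{sec:coupling}

In view of Theorem~\ref{thm:separate}, one cannot expect $x_t$ to follow a fixed solution of the limiting equation beyond times of order $\log N$. We show that for much longer it nearly solves a small perturbation of that equation.

\begin{theorem}\label{thm:coupling}
Let $0<\epsilon\le1$, $1\le T\le c\epsilon\sqrt N$, $0\le s\le T$ and $0\le r\le1/4$ be deterministic. Put $x_0'=(x_s+r\xi)/|x_s+r\xi|$ and $x_t'=\psi_t(x_0')$. The following holds with probability at least $1-Me^{-c\epsilon^2N}$. We have $|\xi|\le2$, the $C^2$ norm of $F$ on $\{|x|\le2\}$ is at most $M$, and there are a linear contraction $\Pi:\R^N\to H$ and a polynomial vector field $\eta$ on $H$ such that:
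\begin{enumerate}
\item the $C^1$ norm of $\eta$ on $\{|X|\le2\}$ is at most $M\epsilon$;
\item $\Pi$ is isometric on the span of $x_0$ and $\xi$, with $\Pi x_0=Vo_1$ and $|\Pi\xi-Vo_2|\le M\epsilon$;
\item if $x=x_t$ or $x=x_t'$ for some $t\le T$, then
\[
|x-\Pi^*\Pi x|\le e^{-T},\qquad |\Pi F(x)-(F_\infty+\eta)(\Pi x)|\le e^{-T}.
\]
\end{enumerate}
The constants can be chosen uniformly for bounded $\sigma$.
\end{theorem}

We begin by writing all the randomness as one Gaussian linear map $G:\FF(\R^N)\to\R^N$. Let $u\otimes A$ denote the map $B\mapsto\ip ABu$. Write $A^{(k)}$ for the component of $A$ in $\Sym^k\R^N$, and $A^{(k)}\cdot v$ for its contraction with a vector $v$ in one index. On the space of linear maps, with the Hilbert--Schmidt inner product, define a symmetric operator $\Sigma$ by
\begin{equation}\label{eq:Sigma}
\ip{u\otimes A}{\Sigma(v\otimes B)}=\ip uv\ip AB+\sum_{k=1}^dk\tau_k\,\ip{A^{(k)}\cdot v}{B^{(k)}\cdot u}.
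\end{equation}
On $\R^N\otimes\Sym^k\R^N$ it equals $1+k\tau_k$ on the fully symmetric tensors and $1-\tau_k$ on their orthogonal complement. Thus $0\le\Sigma\le d+1$. By checking on maps of rank one, we find
\begin{equation}\label{eq:SigmaW}
(\Sigma W)\varphi(x)=f_W(x).
\end{equation}
Let $G$ be centered Gaussian with covariance $\Sigma/N$. Then
\[
f(x)=G\varphi(x),\qquad x_0=Go_1/|Go_1|,\qquad \xi=Go_2
\]
are independent and have the required laws, as one sees by comparing \eqref{eq:Sigma} with \eqref{eq:cov}.

An \emph{exploration} of length $n<N$ is a procedure of the following kind. Start with $E_0=\{0\}$. At step $i$, choose a unit vector $A_i\in\FF(E_{i-1})$ orthogonal to $A_1,\dots,A_{i-1}$, as a measurable function of $GA_1,\dots,GA_{i-1}$. Then set $E_i=E_{i-1}+\R\,GA_i$. Let $g_i$ be the component of $GA_i$ orthogonal to $E_{i-1}$. We will see that $g_i\ne0$ almost surely, so a choice of $A_i$ is always available by a dimension count. Put
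\[
z_i=g_i/|g_i|,\qquad E=E_n,\qquad V_E=\sum_{i=1}^nz_i\otimes A_i:\FF(E)\to E,
\]
and let $P_E$ be the orthogonal projection onto $E$.

\begin{lemma}\label{lem:explore}
Let $0<\epsilon\le1$. For every exploration of length $n\le c\epsilon^2N$, the following holds with probability at least $1-Me^{-c\epsilon^2N}$. We have $\big||g_i|-1\big|\le\epsilon$ for all $i$, and the map $P_Ef-f_{V_E}:E\to E$ has $C^1$ norm at most $M\epsilon$ on $\{|x|\le2\}$.
\end{lemma}

We postpone the proof to the next section. To deduce Theorem~\ref{thm:coupling}, we compute the two solutions to exponential accuracy by an exploration of length $O(T^2)$.

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
We first record a standard estimate. Let $\Lambda$ be a centered Gaussian $j$-linear form on a Euclidean space of dimension $n$, with $j\le d+1$ and with variance at most $(d+1)/N$ on unit vectors. Its norm is at most twice the maximum of its absolute value over a $1/(2j)$-net of the unit sphere. Hence
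\begin{equation}\label{eq:net}
\Pa(\|\Lambda\|>a)\le M^ne^{-cNa^2}\qquad\text{for all }a>0 .
\end{equation}
We apply this to the forms that define the homogeneous parts of $f$. Outside an event of probability $Me^{-cN}$, we have $|\xi|\le2$, and the complexification of $F$ is bounded, with its first two derivatives, by a constant $M_1$ on the complex ball of radius $3$. The error estimates below are made on this good event. Let $h=1/(2M_1)$.

Start the exploration with $A_1=o_1$ and $A_2=o_2$. At any later stage, a single step is enough to learn $GB$ for a given $B\in\FF(E_i)$: we take for $A_{i+1}$ the normalized component of $B$ orthogonal to $A_1,\dots,A_i$, or any admissible vector if this component is zero. After this step $B$ lies in the span of $A_1,\dots,A_{i+1}$, and $GB\in E_{i+1}$.

Let $y_0$ be a known point of the current space $E_i$, and let $y(u)=\sum_jy_ju^j$ solve $\dot y=F(y)$ in $\R^N$. Write $\varphi(y(u))=\sum_jB_ju^j$. The tensor $B_j$ is determined by $y_0,\dots,y_j$ and lies in $\FF$ of their span, and
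\[
(j+1)\,y_{j+1}=GB_j-\sum_{j_1+j_2+j_3=j}\ip{y_{j_1}}{GB_{j_2}}\,y_{j_3}.
\]
So in $m$ steps we can compute the Taylor polynomial $\hat y(u)=\sum_{j\le m}y_ju^j$, whose values then lie in the explored space. If $|y_0|\le2$, then $y$ is holomorphic and bounded by $3$ for $|u|<2h$. By Cauchy's estimates, for $0\le u\le h$ the point $\hat y(u)$ is within $M2^{-m}$ of $y(u)$, and $\varphi(\hat y(u))$ is within $M2^{-m}$ of the span of $B_0,\dots,B_{m-1}$.

Starting from $x_0$ and restarting at each multiple of $h$, we obtain an approximation $\hat x_t$ of $x_t$ for $t\le T$. Starting from $(\hat x_s+r\xi)/|\hat x_s+r\xi|$, we obtain in the same way an approximation of $x_t'$. By Gronwall's lemma the errors are at most $2^{-m}e^{MT}$, provided that this number is small. Take $m=\lceil M_2T\rceil$ with $M_2$ a large constant. The exploration has length $n=2+2m\lceil T/h\rceil\le MT^2$, so Lemma~\ref{lem:explore} applies if the constant in the bound on $T$ is small enough. Let $\mathcal A$ be the span of $A_1,\dots,A_n$. We have shown that for every point $x$ in (3) there is $\hat x\in E$ with
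\begin{equation}\label{eq:hat}
|x-\hat x|+\dist(\varphi(\hat x),\mathcal A)\le2^{-m}e^{MT}.
\end{equation}

Define a linear map $\iota:E\to H$ recursively by $\iota z_i=V\FF(\iota)A_i$. This makes sense because $A_i\in\FF(E_{i-1})$. By induction $\iota$ is an isometry, since $\ip{\iota z_i}{\iota z_j}=\ip{A_i}{A_j}$. By construction $V^*\iota=\FF(\iota)V_E^*$. Also $V\FF(\iota)-\iota V_E$ vanishes on $\mathcal A$ and is isometric on its orthogonal complement. Lemma~\ref{lem:natural} therefore gives
\begin{equation}\label{eq:embed}
|f_V(\iota y)-\iota f_{V_E}(y)|=\dist(\varphi(y),\mathcal A),\qquad y\in E .
\end{equation}
Now set
\[
\Pi=\iota P_E,\qquad \eta_0(X)=\iota\,(P_Ef-f_{V_E})(\iota^*X),\qquad \eta(X)=\eta_0(X)-\ip{X}{\eta_0(X)}X .
\]
Assertion (1) follows from Lemma~\ref{lem:explore}. For (2), note that $x_0=z_1$ and $\xi=g_2+\ip{\xi}{x_0}z_1$, where $|\ip{\xi}{x_0}|\le\epsilon$ outside an event of probability $2e^{-\epsilon^2N/2}$. Finally, \eqref{eq:embed} shows that for $y\in E$ with $|y|\le2$,
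\[
|\Pi F(y)-(F_\infty+\eta)(\Pi y)|\le5\dist(\varphi(y),\mathcal A).
\]
Since $\Pi^*\Pi=P_E$, assertion (3) follows from \eqref{eq:hat} when $M_2$ is large enough.
\end{proof}

\section{Proof of Lemma \ref{lem:explore}}\label{sec:gauss}

The proof has three steps. It rests on the Gaussian conditioning method of Bolthausen~\cite{Bol}. Related non-asymptotic couplings for iterations with Gaussian matrices appear in \cite{LW,Ree}.

The first step is to show that each step of an exploration reveals a fresh Gaussian vector. If $E'$ is a subspace of $\R^N$, then by \eqref{eq:Sigma}
\begin{equation}\label{eq:fresh}
\ip{u\otimes A}{\Sigma(v\otimes B)}=\ip uv\ip AB\qquad\text{whenever }A\in\FF(E')\text{ and }v\perp E' .
\end{equation}
Let $A_1,\dots,A_i\in\FF(E')$ be orthonormal, let $P$ be the projection onto the orthogonal complement of $E'$, and let $g=PGA_i$. By \eqref{eq:fresh}, $g$ has covariance $P/N$ and is uncorrelated with $GA_1,\dots,GA_{i-1}$. It is also uncorrelated with $G-\Sigma(g\otimes A_i)$, because both $G$ and $\Sigma(g\otimes A_i)$ have covariance $\Sigma(Pv\otimes A_i)/N$ with $\ip vg$. We conclude:
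\begin{itemize}
\item[$(*)$] Given $GA_1,\dots,GA_{i-1}$, the vector $g$ has law $\mathcal N(0,P/N)$ and is independent of $G-\Sigma(g\otimes A_i)$.
\end{itemize}
This remains true if each $A_j$ is a function of $GA_1,\dots,GA_{j-1}$ and $E'$ is a function of $GA_1,\dots,GA_{i-1}$. Indeed, conditioning on one observation at a time shows that the conditional law of $G$ is the same as if the $A_j$ had been fixed in advance.

The second step is to make the explored space independent of most of the field. Let $G^0$ be a copy of $G$, and let $\omega_1,\dots,\omega_n$ be $\mathcal N(0,I/N)$ vectors, independent of each other and of $G^0$. Suppose that $G^{i-1}$ has been defined as a function of $G^0,\omega_1,\dots,\omega_{i-1}$ and has the law of $G$. Run the exploration on $G^{i-1}$ until it has produced $E_{i-1}$ and $A_i$. Let $P_i$ be the projection onto $E_{i-1}^\perp$, and put
\[
g_i=P_i\omega_i,\qquad g_i'=P_iG^{i-1}A_i,\qquad G^i=G^{i-1}+\Sigma\big((g_i-g_i')\otimes A_i\big).
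\]
By $(*)$, $G^i$ again has the law of $G$. By \eqref{eq:fresh}, the correction $G^i-G^{i-1}$ vanishes on $A_1,\dots,A_{i-1}$ and sends $A_i$ to $g_i-g_i'$. So the first $i-1$ steps of the exploration are the same for $G^i$ as for $G^{i-1}$, and step $i$ for $G^i$ produces the vector $g_i$. The notation is therefore consistent, and we may take $G=G^n$. Then $E_i$ is the span of $\omega_1,\dots,\omega_i$, and it is independent of $G^0$. For $j>i$, \eqref{eq:fresh} and the symmetry of $\Sigma$ give $P_j(G^i-G^{i-1})A_j=0$. Hence
\[
g_j'=P_jG^0A_j .
\]
By \eqref{eq:SigmaW} we have $f=G^0\varphi+f_W$, where $W=\sum_i(g_i-g_i')\otimes A_i$. For $x\in E$, the vector $W^*x=(P_EW)^*x$ lies in $\FF(E)$, and $D\varphi(x)^*$ maps $\FF(E)$ into $E$. It follows that on $E$
\begin{equation}\label{eq:error}
P_Ef-f_{V_E}=P_EG^0\varphi+f_{W'},\qquad W'=\sum_{i=1}^n\big((|g_i|-1)z_i-P_Eg_i'\big)\otimes A_i .
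\end{equation}

The third step is to bound the right hand side of \eqref{eq:error}. Each of the following three estimates fails with probability at most $Me^{-c\epsilon^2N}$, provided that $n/(\epsilon^2N)$ is small enough. First, $N|g_i|^2$ is a chi-squared variable with $N-i+1$ degrees of freedom, so $\big||g_i|-1\big|\le\epsilon$ for all $i\le n$. Now condition on $\omega_1,\dots,\omega_n$. The spaces $E_i$ become deterministic, while $G^0$ keeps its law. By \eqref{eq:net}, the multilinear forms that define $P_EG^0\varphi$ on $E$ have norm at most $\epsilon$. This is the second estimate. Under the same conditioning, induction shows that $A_i$ is a function of $G^0A_1,\dots,G^0A_{i-1}$. By $(*)$ applied to $G^0$, the vectors $g_i'$ are therefore independent with laws $\mathcal N(0,P_i/N)$. Another application of \eqref{eq:net} gives the third estimate: the $n\times n$ matrix with entries $\ip{z_j}{g_i'}$ has norm at most $\epsilon$.

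Since the $A_i$ are orthonormal, the first and third estimates give $\|W'\|\le2\epsilon$. Both terms in \eqref{eq:error} then have $C^1$ norm at most $M\epsilon$ on $\{|x|\le2\}$, and the lemma is proved.\qed

\section{Proof of the main results}\label{sec:main}

On the event in Theorem~\ref{thm:coupling}, the first two derivatives of $\psi_t$ on the sphere are bounded by $Me^{Mt}$. We use this below without further comment. We may also assume that $N$ is large.

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
With $\gamma_0$ and $\delta_0$ from Theorem~\ref{thm:separate}, set $\gamma=\gamma_0/2$ and $\sigma_0=\min(1,\gamma)$. Apply Theorem~\ref{thm:coupling} with $\epsilon=N^{-1/4}$, $T=cN^{1/4}$ and $s=0$. Let $X_t$ and $X_t'$ be as in Section~\ref{sec:chaos}, with $o=(o_1+ro_2)/\sqrt{1+r^2}$. Then $r/2\le|X_0-X_0'|\le r$, and Gronwall's lemma gives
\begin{equation}\label{eq:shadow}
|\Pi x_t-X_t|+|\Pi x_t'-X_t'|\le MN^{-1/4}e^{Mt},\qquad t\le T .
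\end{equation}

By Theorem~\ref{thm:separate}, $|X_t-X_t'|\ge\delta_0$ at some time $t\le M\log(1/r)$. If $r\ge N^{-c}$ with $c$ small, the right hand side of \eqref{eq:shadow} is less than $\delta_0/2$ at that time. Since $\Pi$ is a contraction, this proves (2).

For (1), take $r=N^{-1/8}$. If $t\le c\log N$ with $c$ small, then $|X_u-X_u'|\le re^{Mt}\le\delta_0$ for all $u\le t$. Theorem~\ref{thm:separate} and \eqref{eq:shadow} give $|x_t'-x_t|\ge cre^{\gamma t}-Mr^2e^{Mt}$. By Taylor's formula, $x_t'-x_t$ is within $Mr^2e^{Mt}$ of $rD\psi_t(x_0)\xi^\perp$. Thus
\[
|D\psi_t(x_0)\xi^\perp|\ge ce^{\gamma t}-MN^{-1/8}e^{Mt}.
\]
The last term tends to zero uniformly for $t$ up to a small multiple of $\log N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:motion}]
Let $\kappa>0$ be the infimum in Theorem~\ref{thm:nozero}. Apply Theorem~\ref{thm:coupling} with a small constant $\epsilon$, with $T=c\epsilon\sqrt N$ and with $s=r=0$. For $t\le T$, the point $\Pi x_t$ is within $e^{-T}$ of the unit sphere of $H$. Hence
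\[
|F(x_t)|\ge|\Pi F(x_t)|\ge\kappa-M\epsilon-Me^{-T}\ge\kappa/2 .
\]
Since $F$ is $M$-Lipschitz on the unit ball, $x_t$ is at distance at least $\kappa/(2M)$ from every equilibrium.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
By Theorem~\ref{thm:sink} and Lyapunov's theorem, there are $\gamma\in(0,1/2)$ and an equivalent inner product $(\cdot,\cdot)$ on $H$ such that $(DF_\infty(X_*)z,z)\le-3\gamma(z,z)$. Fix a small closed ball $\mathcal B$ around $X_*$ for this inner product. Apply Theorem~\ref{thm:coupling} with a small constant $\epsilon$ and with
\[
T=c\epsilon\sqrt N,\qquad s=T,\qquad r=e^{-\gamma T}.
\]
If $\mathcal B$ and then $\epsilon$ are small enough, the field $\tilde F=F_\infty+\eta$ satisfies $(D\tilde F(X)z,z)\le-2\gamma(z,z)$ for $X\in\mathcal B$, and it points uniformly inward on the boundary of $\mathcal B$. Its flow is then a contraction of $\mathcal B$, so $\tilde F$ has a zero $\tilde X\in\mathcal B$, and $|\tilde X-X_*|\le M\epsilon$. A curve $Y$ that starts in $\mathcal B$ and satisfies $|\dot Y-\tilde F(Y)|\le e^{-T}$ stays in $\mathcal B$, and
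\[
|Y_t-\tilde X|\le Me^{-2\gamma t}|Y_0-\tilde X|+Me^{-T}.
\]
By Theorem~\ref{thm:sink} and Gronwall's lemma, $\Pi x_t$ enters $\mathcal B$ in a bounded time, again if $\epsilon$ is small. Put $\tilde x=\Pi^*\tilde X$. Applying the last bound first to $\Pi x_t$ and then to $\Pi x_t'$, and using $e^{-T}\le r^2$, we obtain
\begin{equation}\label{eq:near}
|x_t-\tilde x|\le Me^{-2\gamma t},\qquad |x_t'-\tilde x|\le Mre^{-2\gamma t}+Mr^2,\qquad t\le T .
\end{equation}
In particular $|x_t-x_T|\le Mr^2$ for $T-1\le t\le T$. Integrating the ODE over this interval shows that $|F(x_T)|\le Mr^2$.

It remains to pass from time $T$ to infinite time. Let $t_0=\gamma^{-1}\log N$, and let $\xi_T$ be the projection of $\xi$ onto $x_T^\perp$. We have $|\psi_{t_0}(x_T)-x_T|\le N^Mr^2$. By \eqref{eq:near} and Taylor's formula,
\[
|D\psi_{t_0}(x_T)\xi_T|\le MN^{-2}+N^Mr\le MN^{-2}.
\]
The vector $\xi$ is independent of $f$ and $x_0$. Outside an event of probability $N^{-1/2}$, its component along a top right singular vector of $D\psi_{t_0}(x_T)$ therefore has size at least $1/N$. Then $\|D\psi_{t_0}(x_T)\|\le M/N$. Consequently $\psi_{t_0}$ maps the spherical cap of radius $r$ around $x_T$ into itself, and it contracts geodesic distances in this cap by the factor $N^{-1/2}$.

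Let $x_\infty$ be its fixed point in the cap. The vector $F(x_\infty)$ is fixed by the strict contraction $D\psi_{t_0}(x_\infty)$, so it is zero. Then $D\psi_{t_0}(x_\infty)$ is the exponential of $t_0$ times the Jacobian of $F$ on the sphere at $x_\infty$, and so all eigenvalues of this Jacobian have negative real part. For $t\le T$, \eqref{eq:near} gives $|x_t-x_\infty|\le Me^{-\gamma t}$. For $T+jt_0\le t\le T+(j+1)t_0$ with an integer $j\ge0$, we have $|x_t-x_\infty|\le N^{M-j/2}r\le e^{-\gamma t/2}$.
\end{proof}

\end{document}
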